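# Non-amenable groups are almost Ramanujan

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that every non-amenable discrete group has arbitrarily large finite symmetric subsets $S$ with spectral radius $|S|^{-1/2+o(1)}$. The exponent is optimal. It follows that no group has Littlewood exponent strictly between 1 and 2. This settles a question of Gerasimova, Gruber, Monod and Thom except at the endpoint 2. We also construct a non-amenable group with Littlewood exponent at most 3.

Finally, suppose that for a single $p\ne2$ every self-adjoint element of the group ring has real spectrum on $\ell^p$. We show that the group is then amenable. For $1<p<\infty$, Samei and Wiersma had proved this for discrete groups only under additional hypotheses such as rapid decay.

The main tool is the wide replacement walk, which Jalan and Moshkovitz, following Ta-Shma, used to construct small-bias sets in finite abelian groups.

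## 1. Introduction

All groups are discrete, and $\lambda$ denotes the left regular representation. For a non-empty finite symmetric set $S\subset\Gamma$, put
$$\rho(\Gamma,S)=\frac{\|\lambda(1_S)\|_{2\to2}}{|S|}.$$
Testing on $\delta_e$ gives $\rho(\Gamma,S)\ge |S|^{-1/2}$. By Kesten's theorem [K], $\Gamma$ is non-amenable if and only if $\rho(\Gamma,S)<1$ for some $S$.

Gerasimova, Gruber, Monod and Thom [GGMT] introduced two invariants that measure how non-amenable an infinite group is. The first is the *spectral exponent*
$$r(\Gamma)=\limsup_{|S|\to\infty}\frac{-\log\rho(\Gamma,S)}{\log|S|}\in[0,\tfrac12].$$

For the second, let $T_1(\Gamma)$ be the space of functions $f:\Gamma\to\mathbb C$ that can be written as $f(x^{-1}y)=f_1(x,y)+f_2(x,y)$ with
$$\sup_x\sum_y|f_1(x,y)|<\infty,\qquad \sup_y\sum_x|f_2(x,y)|<\infty .$$
The *Littlewood exponent* is
$$\operatorname{Lit}(\Gamma)=\inf\{p: T_1(\Gamma)\subset\ell^p(\Gamma)\}.$$
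It governs the asymptotics of the Cheeger constants of the Cayley graphs of $\Gamma$. Infinite amenable groups have $r=0$ and $\operatorname{Lit}=1$. Groups containing a non-abelian free subgroup have $r=1/2$ and $\operatorname{Lit}=\infty$.

The problem is to determine what happens in between. In the words of [GGMT]: "A major question is to exhibit groups with $1<\operatorname{Lit}(\Gamma)<\infty$, and particularly with $1<\operatorname{Lit}(\Gamma)\le2$."

### Best previous results

To my knowledge, the state of the art was as follows.

* Thom [Th] proved $r(\Gamma)>0$ for every non-amenable $\Gamma$, and [GGMT] deduced $\operatorname{Lit}(\Gamma)>1$. Neither bound is uniform in $\Gamma$.
* [GGMT] proved $\operatorname{Lit}(\Gamma)\notin(1,2)$ for groups with rapid decay. They proved $\operatorname{Lit}\ge3/2$ for the free Burnside groups $B(m,a)$ with $m\ge2$ and odd $a\ge665$.
* [GGMT] constructed a group with $1<\operatorname{Lit}<\infty$. Their upper bound is $1/\epsilon$, for a constant $\epsilon$ coming from small cancellation theory.
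* Samei and Wiersma [SW] proved that a locally compact group $G$ is amenable if every self-adjoint element of $C_c(G)$ has real spectrum in $L^1(G)$. They asked for an analogue in the algebra $\mathrm{PF}_p^*(G)$, the completion of $L^1(G)$ in the larger of the convolution norms on $L^p$ and its dual. They obtained the amenability conclusion for $p\neq 2$ when $G$ has rapid decay or the Kunze–Stein property.

The Littlewood exponent was motivated by Dixmier's problem, because unitarisable groups satisfy $\operatorname{Lit}\le2$. That problem was recently solved for discrete groups [OAI], using matrix-valued kernels. Non-unitarisability does not by itself give a lower bound on the scalar invariant $\operatorname{Lit}$.

### New results

**Theorem A.** Let $\Gamma$ be non-amenable and let $\varepsilon>0$. There are arbitrarily large finite symmetric sets $S\subset\Gamma$ with
$$\rho(\Gamma,S)\le|S|^{-1/2+\varepsilon}.$$
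Hence $r$ takes exactly two values on infinite groups: $0$ on amenable groups and $1/2$ on all others.

**Theorem B.** Every non-amenable group has $\operatorname{Lit}(\Gamma)\ge2$. Hence no group has $1<\operatorname{Lit}(\Gamma)<2$.

In particular, the bound for the Burnside groups above improves from $3/2$ to $2$.

**Theorem C.** Let $\Gamma$ be non-amenable and let $p\in[1,\infty]$ with $p\ne2$. There is a finite symmetric $S\subset\Gamma$ such that the spectrum of $\lambda(1_S)$ on $\ell^p(\Gamma)$ is not contained in $\mathbb R$. Consequently the self-adjoint element $1_S$ has non-real spectrum in $\mathrm{PF}^*_p(\Gamma)$.

**Theorem D.** There is a finitely generated non-amenable group $\Lambda$ with $2\le\operatorname{Lit}(\Lambda)\le3$.

Thus the infimum of $\operatorname{Lit}$ over non-amenable groups lies in $[2,3]$. I do not decide whether some group has $\operatorname{Lit}=2$, which is the one remaining case of the question quoted above. I also do not treat non-discrete groups in Theorem C.

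### Method and credit

Jalan and Moshkovitz [JM] amplify a constant spectral gap to a nearly optimal one by multiplying group elements along a wide replacement walk. The idea comes from Ben-Aroya and Ta-Shma [BT] and Ta-Shma [TS]. The state of the walk has $w$ registers. Either the state is non-uniform and an expander contracts it, or it is uniform and the next $w$ labels are independent. So only one step in $w$ is wasted.

Jeronimo, Mittal, Roy and Wigderson [JMRW] extended this amplification from characters to operators on Hilbert space. Proposition 2 is a version of their theorem, and I claim no novelty for it. I include a short proof to keep Theorems A–C self-contained. The new step in those theorems is to apply it to the regular representation of a non-amenable group and draw the consequences.

The interpolation step in Theorem C follows the idea of [SW]. Theorem D uses the direct limit scheme of [GGMT] and Gromov's randomly labelled graphs [Gr]. Its new ingredient is to replace small cancellation by a deletion argument combined with the Dehn filling theorem of Agol, Groves and Manning [AGM].

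## 2. The wide walk

A list $A$ of elements of $\mathbb F_2^m$ is *$\beta$-biased* if $|\mathbb E_{a\in A}\chi(a)|\le\beta$ for every non-trivial character $\chi$. The following lemma is standard.

**Lemma 1.** For $m\ge1$ and $0<\beta<1$, there is a $\beta$-biased list in $\mathbb F_2^m$ of length $d=\lceil4m/\beta^2\rceil$.

*Proof.* Choose the entries independently and uniformly. By Hoeffding's inequality, a fixed non-trivial character violates the bound with probability at most $2e^{-d\beta^2/2}\le2e^{-2m}$. Since $2^m\cdot2e^{-2m}<1$, some list works. ∎

Fix integers $b\ge1$ and $w\ge2$. Put $Q=\mathbb F_2^b$ and $V=Q^w$. For $x=(x_1,\dots,x_w)\in V$, define
$$\sigma x=(x_2,\dots,x_w,x_1),\qquad \ell(x)=x_1 .$$
Let $A$ be a $\beta$-biased list in $V$ of length $d$. The *wide walk* starts at a uniformly random $X_1\in V$ and moves by
$$X_{i+1}=\sigma X_i+a_i,$$
where the $a_i$ are independent uniform entries of $A$. Thus $(X_1,\dots,X_t)$ is determined by one of $2^{bw}d^{t-1}$ equally likely choices.

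**Proposition 2.** Let $(u_q)_{q\in Q}$ be unitary operators on a Hilbert space $\mathcal H$ with $\|\mathbb E_qu_q\|\le\beta$. For every $t\ge1$, the operator
$$M_t=\mathbb E\big[u_{\ell(X_1)}u_{\ell(X_2)}\cdots u_{\ell(X_t)}\big]$$
satisfies $\|M_t\|\le\big(2\beta^{1-1/w}\big)^t$.

*Proof.* Give $V$ the uniform probability measure. On $L^2(V;\mathcal H)$, define
$$(Uf)(x)=u_{\ell(x)}f(x),\qquad (Wf)(x)=\mathbb E_{a\in A}f(\sigma x+a).$$
The operator $U$ is unitary. Let $J:\mathcal H\to L^2(V;\mathcal H)$ be the isometry onto the constant functions, and put $R=W-JJ^*$.

Averaging over translations by $A$ multiplies the $\chi$-Fourier coefficient of $f$ by $\mathbb E_{a\in A}\chi(a)$. Composition with $\sigma$ is unitary and fixes the constants. Therefore $\|R\|\le\beta$.

By the definition of the walk, $M_t=J^*U(WU)^{t-1}J$. Put
$$N_t=J^*U(RU)^{t-1}J .$$
Substituting $W=JJ^*+R$ and expanding gives
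$$M_t=\sum_{t_1+\dots+t_k=t}N_{t_1}N_{t_2}\cdots N_{t_k}.\tag{1}$$
The sum runs over the $2^{t-1}$ compositions of $t$ into positive parts.

We claim that $N_t=0$ for $2\le t\le w$. Fix such a $t$ and condition on $a_1,\dots,a_{t-1}$. For $i\le t$, the label $\ell(X_i)$ is the $i$-th coordinate of $X_1$ plus a constant. So the $t$ labels are independent and uniform, and $M_t=M_1^t=N_1^t$. By induction, $N_2=\dots=N_{t-1}=0$, so (1) reads $M_t=N_1^t+N_t$. This proves the claim.

Next, $\|N_1\|=\|\mathbb E_qu_q\|\le\beta$. For $t>w$ we have $\|N_t\|\le\beta^{t-1}\le\beta^{t(1-1/w)}$. Hence $\|N_t\|\le\beta^{t(1-1/w)}$ for every $t\ge1$. Each term of (1) therefore has norm at most $\beta^{t(1-1/w)}$, and the proposition follows. ∎

## 3. Proofs of Theorems A and B

### Proof of Theorem A

Fix $0<\delta<1/4$.

**Step 1: the base list.** By Kesten's theorem, there is a finite list of elements of $\Gamma$ whose average under $\lambda$ has norm less than 1. Appending copies of $e$ preserves this property. So we may assume that the list has length $2^{b_0}$ with $b_0\ge1$. Call the norm $\rho_0\in(0,1)$.

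For $j\ge1$, list all products of $j$ entries, with multiplicity. Index them as $(g_q)_{q\in Q}$, where $Q=\mathbb F_2^b$ and $b=b_0j$. Then
$$\|\mathbb E_q\lambda(g_q)\|\le\beta:=\rho_0^{\,j}.$$

**Step 2: parameters.** Choose an integer $w>1/\delta$. Lemma 1 gives a $\beta$-biased list in $Q^w$ of length $d=\lceil4b_0jw/\beta^2\rceil$. Define $\gamma$ by $d^{-\gamma}=2\beta^{1-1/w}$. As $j\to\infty$ with $w$ fixed,
$$\gamma=\frac{(1-1/w)\,j\log(1/\rho_0)-\log2}{2j\log(1/\rho_0)+O(\log j)}\longrightarrow\frac12-\frac1{2w}.$$
Fix $j$ so large that $\gamma>1/2-\delta$.

**Step 3: the walk.** Let $K=2^{bw}d^{t-1}$. Let $f(g)$ be the number of the $K$ choices of walk for which $g_{\ell(X_1)}\cdots g_{\ell(X_t)}=g$. Then $f$ takes non-negative integer values and $\|f\|_1=K$.

Proposition 2 gives $\|\lambda(f)\|\le Kd^{-\gamma t}$. Since $K$ is a constant multiple of $d^t$, all sufficiently large $t$ satisfy
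$$\|\lambda(f)\|\le K^{1/2+\delta}.\tag{2}$$

**Step 4: from a multiset to a set.** Let $S=\operatorname{supp}f\cup(\operatorname{supp}f)^{-1}$. Then $1_S(g)\le f(g)+f(g^{-1})$ for all $g$. The convolution norm is monotone on non-negative functions, so
$$\|\lambda(1_S)\|\le2K^{1/2+\delta}.$$
Also $\|f\|_2=\|\lambda(f)\delta_e\|_2\le\|\lambda(f)\|$. By Cauchy–Schwarz and (2),
$$|S|\ge\frac{\|f\|_1^2}{\|f\|_2^2}\ge K^{1-2\delta}.$$
Thus $|S|\to\infty$ as $t\to\infty$, and
$$\|\lambda(1_S)\|\le2\,|S|^{(1/2+\delta)/(1-2\delta)}.$$
Taking $\delta$ small enough in terms of $\varepsilon$, and then $t$ large, proves the theorem. ∎

### Proof of Theorem B

For $f:\Gamma\to\mathbb C$, put
$$D(f)=\sup_Y\frac1{|Y|}\sum_{x,y\in Y}|f(x^{-1}y)|,$$
where $Y$ ranges over the non-empty finite subsets of $\Gamma$. For symmetric $S$, the number $D(1_S)$ is the supremum of the average degrees of the finite subgraphs of $\operatorname{Cay}(\Gamma,S)$.

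We use two facts from [GGMT, §§2 and 4], where $D$ is called $N'$.

1. $T_1(\Gamma)$ is a Banach space, and $D$ is an equivalent norm on it.
2. For every non-empty finite symmetric $S$, the Cheeger inequalities give
$$\tfrac12\,|S|\,\rho(\Gamma,S)^2\le D(1_S)\le|S|\,\rho(\Gamma,S).\tag{3}$$

Let $\Gamma$ be non-amenable and suppose that $\operatorname{Lit}(\Gamma)<2$. Then $T_1(\Gamma)\subset\ell^p(\Gamma)$ for some $1\le p<2$. Point evaluations are continuous on both spaces. By the closed graph theorem, there is a constant $C$ with $\|f\|_p\le C\,D(f)$ for all $f\in T_1(\Gamma)$.

Choose $0<\varepsilon<1/p-1/2$. By Theorem A and (3), arbitrarily large sets $S$ satisfy
$$|S|^{1/p}\le C\,D(1_S)\le C\,|S|^{1/2+\varepsilon}.$$
This is impossible, so $\operatorname{Lit}(\Gamma)\ge2$. The last assertion follows because amenable groups have $\operatorname{Lit}\le1$ [GGMT]. ∎

## 4. Proof of Theorem C

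For symmetric $S$ and $p>2$, the operator $\lambda(1_S)$ on $\ell^p$ is the Banach adjoint of the same operator on $\ell^{p'}$, where $p'$ is the conjugate exponent. The two have the same spectrum. So we may assume $1\le p<2$.

Define $q\in(p,2)$ by
$$\frac1q=\frac12\Big(\frac1p+\frac12\Big).$$
By Theorem A, there is a finite symmetric $S$ such that $T=\lambda(1_S)$ satisfies $\|T\|_{2\to2}<|S|^{1/q}$. Write $\Sigma_s$ for the spectrum of $T$ on $\ell^s(\Gamma)$.

The function $T^n\delta_e$ takes non-negative integer values and has sum $|S|^n$. Hence $\|T^n\delta_e\|_q^q\ge|S|^n$, and the spectral radius of $T$ on $\ell^q$ is at least $|S|^{1/q}$. So there is $x\in\Sigma_q$ with
$$c:=|x|-\|T\|_{2\to2}>0 .$$

Suppose that $\Sigma_p\subset\mathbb R$, and let $z\notin\mathbb R$. Then $z-T$ is invertible on both $\ell^p$ and $\ell^2$. The two inverses agree on $\ell^p$, because $\ell^p\subset\ell^2$ and $z-T$ is injective on $\ell^2$.

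By the Riesz–Thorin theorem, this inverse is bounded on $\ell^q$. By density of $\ell^p$, it inverts $z-T$ there. Thus $\Sigma_q\subset\mathbb R$, and in particular $x$ is real.

The Riesz–Thorin theorem also gives, for every $n\geq 1$,
$$\|(z-T)^{-n}\|_{q\to q}^2\le\|(z-T)^{-n}\|_{p\to p}\,\|(z-T)^{-n}\|_{2\to2}.$$
The spectral radius of $(z-T)^{-1}$ on $\ell^s$ is $1/\operatorname{dist}(z,\Sigma_s)$. Taking $n$-th roots and letting $n\to\infty$, we obtain
$$\operatorname{dist}(z,\Sigma_q)^2\ge\operatorname{dist}(z,\Sigma_p)\,\operatorname{dist}(z,\Sigma_2).$$
Now take $z=x+iy$ with $0<y<c$. The left side is at most $y^2$ and the right side is at least $yc$. This is a contradiction, so $\Sigma_p\not\subset\mathbb R$.

Finally, $\lambda$ extends to a unital homomorphism $\mathrm{PF}_p^*(\Gamma)\to B(\ell^p(\Gamma))$. So the spectrum of $1_S$ in $\mathrm{PF}_p^*(\Gamma)$ contains $\Sigma_p$. ∎

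## 5. Proof of Theorem D

We construct an infinite Kazhdan group $\Lambda$ such that
$$D(1_S)\ge\tfrac1{512}\,|S|^{1/3}\quad\text{for every non-empty finite symmetric }S\subset\Lambda.\tag{4}$$

We treat one set $S$ at a time. If its spectral radius $\rho$ is large, (3) already provides a dense finite subgraph. If $\rho$ is small, we map a periodic tree of degree about $1/\rho$ into the Cayley graph, and make its image finite in a quotient group.

### 5.1 Cited results

A hyperbolic group is *virtually special* if it has a finite-index subgroup that is the fundamental group of a compact special cube complex. Finitely generated free groups are examples. A virtually special group has a finite-index subgroup that embeds in a right-angled Artin group [HW]. Right-angled Artin groups have the Haagerup property, so a virtually special group contains no infinite Kazhdan subgroup.

The *height* of a subgroup $H\le G$ is the largest number of distinct cosets $g_iH$ for which $\bigcap_i g_iHg_i^{-1}$ is infinite. It is zero exactly when $H$ is finite. It is finite when $H$ is a quasiconvex subgroup of a hyperbolic group [GMRS].

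We use the following four results.

**(F1) Local-to-global principle** [CDP, Chapter 3]. Given a hyperbolic geodesic space and quasi-geodesic constants, there is $L$ such that every $L$-local quasi-geodesic with those constants is a global quasi-geodesic. The global constants do not depend on the path.

**(F2) Height reduction** [AGM, the inductive step in the proof of Theorem A.1]. Let $G$ be hyperbolic and let $H\le G$ be infinite, quasiconvex and virtually special. Then $G$ is hyperbolic relative to subgroups $P_1,\dots,P_m$ with the following properties.

* Each $P_i$ has a finite-index subgroup contained in a conjugate of $H$.
* For every finite $B\subset G\setminus\{e\}$, there are finite-index normal subgroups $N_i\trianglelefteq P_i$, disjoint from $B$, such that $\bar G=G/\langle\!\langle N_1,\dots,N_m\rangle\!\rangle$ is hyperbolic and the image of $H$ in $\bar G$ is quasiconvex, virtually special and of strictly smaller height.

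This result rests on Wise's malnormal special quotient theorem.

**(F3) Enlarging a peripheral structure** [O1]. If an infinite group $G$ is hyperbolic relative to proper subgroups $P_1,\dots,P_m$, then it has an infinite virtually cyclic subgroup $E$ such that $G$ is hyperbolic relative to $P_1,\dots,P_m,E$.

**(F4) Dehn filling** [O2, Theorem 1.1]. Let $G$ be hyperbolic relative to $P_1,\dots,P_m$, and let $F\subset G$ be finite. There is a finite $B\subset G\setminus\{e\}$ with the following property. If the normal subgroups $N_i\trianglelefteq P_i$ are disjoint from $B$, then each $P_i/N_i$ embeds in $G/\langle\!\langle N_1,\dots,N_m\rangle\!\rangle$, and the quotient map is injective on $F$.

### 5.2 Making a subgroup finite

Call a group *admissible* if it is infinite, hyperbolic and Kazhdan. Cocompact lattices in $\mathrm{Sp}(2,1)$ are admissible.

**Lemma 3.** Let $G$ be admissible, let $H\le G$ be quasiconvex and virtually special, and let $F\subset G$ be finite. There is a surjective homomorphism $\varphi$ from $G$ to an admissible group such that $\varphi$ is injective on $F$ and $\varphi(H)$ is finite.

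*Proof.* We use induction on the height of $H$. If $H$ is finite, take the identity map.

Otherwise, take $P_1,\dots,P_m$ from (F2). Each $P_i$ is a proper subgroup. Indeed, if $P_i=G$, then $H$ would contain a finite-index subgroup of $G$, which is an infinite Kazhdan group.

Take $E$ from (F3). Apply (F4) to the family $P_1,\dots,P_m,E$ and the set $F$, obtaining a finite set $B$. Choose the $N_i$ as in (F2) for this $B$, and use the trivial normal subgroup of $E$.

By (F4), the quotient map $G\to\bar G$ is injective on $F$ and on $E$. So $\bar G$ is infinite. It is hyperbolic by (F2), and it is Kazhdan because it is a quotient of $G$. The image of $H$ is quasiconvex, virtually special and of smaller height. Apply the induction hypothesis to the images of $H$ and $F$ in $\bar G$. ∎

### 5.3 Periodic trees in Cayley graphs

**Lemma 4.** Let $G$ be an infinite hyperbolic group, let $S\subset G$ be non-empty, finite and symmetric, and put $\rho=\rho(G,S)$. Let $k\ge2$ be an integer with $8k\rho\le1$. Then there are a finitely generated free quasiconvex subgroup $H\le G$ and a non-empty set $X\subset G$ such that:

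* $X$ is a union of finitely many cosets $Hx$;
* for every $x\in X$, at least $k$ elements $s\in S$ satisfy $xs\in X$.

*Proof.* Fix a word length $|\cdot|$ on $G$. Balls grow at most exponentially, so there is $\kappa>0$ with
$$\#\{g:|g|<\kappa l\}\le2^l\qquad\text{for all integers }l\ge1 .$$
Put $C=\max_{s\in S}|s|$. By (F1), we can fix an integer $L\ge2$ such that every sequence $(g_i)$ satisfying
$$\kappa|i-j|\le|g_i^{-1}g_j|\le C|i-j|\qquad\text{whenever }|i-j|\le L\tag{5}$$
is a quasi-geodesic, with uniform constants.

*Random labels.* Take a finite $2k$-regular graph of girth greater than $L$ [ES], and let $n$ be its number of vertices. Orient its edges and label them by independent uniform elements of $S$. An edge traversed backwards carries the inverse label, which is also uniform in $S$. The label of a path is the product of its edge labels.

A non-backtracking path of length $l\le L$ uses distinct edges. So its label equals any given $g\in G$ with probability
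$$\big\langle(|S|^{-1}\lambda(1_S))^l\delta_e,\delta_g\big\rangle\le\rho^l .$$
Call such a path *bad* if its label has word length less than $\kappa l$. The expected number of bad paths is at most
$$\sum_{l=1}^Ln\,(2k)^l\,2^l\rho^l\le n\sum_{l=1}^L2^{-l}<n .$$
Fix a labelling with fewer than $n$ bad paths.

*Deletion.* Delete one edge from each bad path. More than $(k-1)n$ edges remain. Now repeatedly delete vertices of degree at most $k-1$. This removes at most $(k-1)n$ edges in total, so a non-empty graph survives. Let $\Theta$ be one of its connected components. It has minimum degree at least $k$ and contains no bad path.

*The subgroup.* Let $\widetilde\Theta$ be the universal covering tree of $\Theta$, with the lifted labels and a base vertex. For a vertex $v$ of $\widetilde\Theta$, let $\iota(v)\in G$ be the label of the path from the base vertex to $v$. The map $\iota$ is equivariant for the homomorphism $h:\pi_1(\Theta)\to G$ that sends a loop to its label.

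Since $\Theta$ has no bad path, the image under $\iota$ of every geodesic in $\widetilde\Theta$ satisfies (5). So $\iota$ is a quasi-isometric embedding. The group $\pi_1(\Theta)$ acts freely and cocompactly on $\widetilde\Theta$, so $h$ is also a quasi-isometric embedding.

The kernel of $h$ is therefore finite, and hence trivial because $\pi_1(\Theta)$ is free. Thus $H=h(\pi_1(\Theta))$ is finitely generated, free and undistorted. In a hyperbolic group, undistorted subgroups are quasiconvex.

Let $X$ be the image of $\iota$. Since $\Theta$ is finite, $X$ is a union of finitely many cosets $Hx$. Two distinct neighbours of a vertex of $\widetilde\Theta$ are at distance 2, so they have distinct images by (5). Hence the edges leaving that vertex carry at least $k$ distinct labels. This proves the second property. ∎

### 5.4 The inductive step

**Lemma 5.** Let $G$ be admissible, let $S\subset G$ be non-empty, finite and symmetric, and let $F\subset G$ be finite. There are a surjective homomorphism $\varphi:G\to\bar G$ to an admissible group, injective on $F\cup S$, and a non-empty finite set $Y\subset\bar G$ with
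$$\#\{(y,s)\in Y\times\varphi(S):ys\in Y\}\ge\tfrac1{512}\,|S|^{1/3}\,|Y| .$$

*Proof.* Put $K=|S|$ and $\rho=\rho(G,S)$.

Suppose first that $\rho>K^{-1/3}/16$. Then (3) gives $D(1_S)>K^{1/3}/512$. So a suitable $Y$ exists in $G$, and we take $\varphi$ to be the identity.

Now suppose that $\rho\le K^{-1/3}/16$. Then $K\ge2$, since $K=1$ forces $\rho=1$. The integer $k=\lceil K^{1/3}\rceil$ satisfies $2\le k\le2K^{1/3}$, so $8k\rho\le1$.

Take $H$ and $X$ from Lemma 4. Apply Lemma 3 to $H$ and $F\cup S$ to obtain $\varphi$. The set $Y=\varphi(X)$ is finite, because $\varphi(H)$ is finite. Since $\varphi$ is injective on $S$, every $y\in Y$ has at least $k$ elements $s\in\varphi(S)$ with $ys\in Y$. ∎

### 5.5 The limit group

Let $G_0$ be admissible and put $F_0=\emptyset$. Enumerate the non-empty finite symmetric subsets of $G_0$ as $A_1,A_2,\dots$.

Suppose that an admissible quotient $G_{n-1}$ of $G_0$ and a finite set $F_{n-1}\subset G_{n-1}$ have been defined. Let $S_n$ be the image of $A_n$ in $G_{n-1}$. Apply Lemma 5 to $S_n$ and $F_{n-1}$, obtaining $\varphi_n:G_{n-1}\to G_n$ and $Y_n\subset G_n$. Choose a finite set $F_n\subset G_n$ with
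$$F_n\supset\varphi_n(F_{n-1}\cup S_n)\cup Y_n,\qquad|F_n|\ge n .$$

Let $\Lambda$ be the direct limit of the groups $G_n$. Each later map is injective on the image of $F_n$, so $G_n\to\Lambda$ is injective on $F_n$. Thus $\Lambda$ is infinite. As a quotient of $G_0$, it is finitely generated and Kazhdan. It is therefore non-amenable, and Theorem B gives $\operatorname{Lit}(\Lambda)\ge2$.

Every non-empty finite symmetric $S\subset\Lambda$ is the image of some $A_n$. Both $S_n$ and $Y_n$ map injectively to $\Lambda$. So $|S|=|S_n|$, and the image of $Y_n$ proves (4).

It remains to deduce $\operatorname{Lit}(\Lambda)\le3$. Let $f\in T_1(\Lambda)$ and $\tau>0$. Let $Z$ be a non-empty finite subset of $\{g:|f(g)|\ge\tau\}$. By (4) and the symmetry $D(1_{Z^{-1}})=D(1_Z)$,
$$\tfrac1{512}|Z|^{1/3}\le D(1_{Z\cup Z^{-1}})\le2D(1_Z)\le\frac{2D(f)}{\tau}.$$
Hence
$$\#\{g:|f(g)|\ge\tau\}\le\Big(\frac{1024\,D(f)}{\tau}\Big)^3\qquad\text{for all }\tau>0 .$$
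Summing over dyadic values of $\tau$ shows that $f\in\ell^p(\Lambda)$ for every $p>3$. Therefore $\operatorname{Lit}(\Lambda)\le3$. ∎
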